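\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Fo}{\mathcal{F}}
\newcommand{\PM}{\mathcal{P}(M)}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\oX}{\overline{X}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rad}{Rad}

\title[Locality of the Braverman--Kazhdan Schwartz space]{Locality of the Braverman--Kazhdan Schwartz space for arbitrary parabolic subgroups}
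\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Braverman and Kazhdan that the Schwartz space of $G/[P,P]$ over a non-Archimedean local field is local on the affine closure. The result holds for every parabolic subgroup $P$, and for non-split as well as split groups. We identify the germs of Schwartz functions along each boundary stratum in terms of a Levi subgroup. We then show that the Schwartz space is projective over the abelianized Levi factor, and that it consists of the smooth square-integrable functions which have bounded support together with one of their Fourier transforms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{BK99}, building on the Fourier transforms of Gelfand and Graev, A. Braverman and D. Kazhdan attached a Schwartz space to the basic affine space of a split group $G$ over a non-Archimedean local field $F$. They extended the construction in \cite{BK02} to the spaces $X_P=G/[P,P]$, where $P$ is any parabolic subgroup. For parabolic subgroups $P,Q$ with a common Levi factor $M$, they defined a unitary operator $\Fo_{P|Q}:L^2(X_Q)\to L^2(X_P)$, and they set
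\[
\Sch(X_P)=\sum_{Q}\Fo_{P|Q}\,\Cc(X_Q).
\]
Like the glued category of \cite{KL}, this space is assembled from one piece for each chamber. Its definition does not say how its elements behave near the boundary of the affine closure $\oX_P$. When $X_P=F^n\setminus\{0\}$ one gets $\Cc(F^n)$. Braverman and Kazhdan conjectured that in general $\Sch(X_P)$ is \emph{local} on $\oX_P$; see \cite[\S5]{BK02} and \cite[Conjecture 1.1]{Hsu}.

In this paper, we prove this conjecture for all $P$. Throughout, $F$ has arbitrary characteristic and $G$ is a connected reductive group with simply connected derived group. We do not assume that $G$ is split. The operators $\Fo_{P|Q}$ are defined in this generality in Section \ref{sec:fourier}, and for split groups the resulting space is that of \cite{BK02}. Call a subset of $X_P$ \emph{bounded} if it has compact closure in $\oX_P$.

\begin{theorem}\label{thm:local}
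Every $f\in\Sch(X_P)$ has bounded support, and $\varphi f\in\Sch(X_P)$ for every locally constant function $\varphi$ on $\oX_P$. Hence $\Sch(X_P)$ is the space of compactly supported sections of a sheaf $\underline{\Sch}$ on $\oX_P$ which extends the sheaf of locally constant functions on $X_P$.
\end{theorem}

Earlier work on this question concerns maximal parabolic subgroups. J. Getz and B. Liu \cite{GL} introduced a second Schwartz space, defined by the poles of Mellin transforms, for the Siegel parabolic of a symplectic group. Getz, C.-H. Hsu and S. Leslie \cite{GHL} extended it to all maximal parabolic subgroups of split simple groups. For classical groups and $G_2$, Hsu \cite{Hsu} showed that the two spaces agree and established locality. When $G$ is split and simple and $P$ is maximal, the boundary is a single point, so locality follows from the statement about supports. For other $P$ the boundary has strata of positive dimension, and one must also be able to cut a Schwartz function along them.

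These strata are the spaces $X_R$, for parabolic subgroups $R\supset P$. Let $G_R$ be the derived group of a Levi factor of $R$, and let $Y_P$ be the analogue of $X_P$ for the parabolic subgroup $P\cap G_R$ of $G_R$. The stratum $X_R$ has an open neighborhood $V_R\subset\oX_P$ which fibers over $X_R$ with fiber $\oY_P$. Our second result says that the sheaf $\underline{\Sch}$ respects this structure.

\begin{theorem}\label{thm:germs}
The elements of $\Sch(X_P)$ whose support has compact closure in $V_R$ are exactly those of $\sum_{Q\subset R}\Fo_{P|Q}\Cc(X_Q)$. The Schwartz functions supported over a compact open subset $\Omega\subset X_R$ form the space $C^\infty(\Omega)\otimes\Sch(Y_P)$. In particular, the stalk of $\underline{\Sch}$ at a point of $X_R$ is isomorphic to the stalk of the corresponding sheaf on $\oY_P$ at its vertex.
\end{theorem}

In \cite[\S3]{BK99} and \cite[\S5]{BK18}, Schwartz spaces attached to cuspidal data are studied as modules over a ring of functions on characters. In \cite{BBP}, the Kazhdan--Laumon category of $D$-modules is studied by passing, for each weight, to a chamber in which that weight is dominant. We combine these two ideas to describe $\Sch(X_P)$ as a module over $T=M/[M,M]$.

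\begin{theorem}\label{thm:proj}
The space $\Sch(X_P)$ is a projective smooth $T$-module. Let $\chi$ be a character of $T$, and choose $Q$ so that $\re\chi$ lies in the closed dominant chamber of $Q$. Then the space of $(T,\chi)$-coinvariants of $\Sch(X_P)$ is isomorphic to the degenerate principal series $I_Q(\chi)$.
\end{theorem}

A function in $L^2(F^n)$ lies in $\Cc(F^n)$ exactly when it and its Fourier transform have bounded support. We conclude with the corresponding statement for $X_P$. It involves only the opposite parabolic subgroup $P^-$, however many chambers there are.

\begin{theorem}\label{thm:support}
A function $f\in L^2(X_P)$ lies in $\Sch(X_P)$ if and only if it is fixed by an open subgroup of $G$ and both $f$ and $\Fo_{P^-|P}f$ have bounded support.
\end{theorem}

The proofs are independent of the type of $G$, and they do not require the exact poles of intertwining operators. We use only that the poles of each wall-crossing operator lie on one side of the wall. To cut a Schwartz function along $X_R$, we first move it to the nearest chamber adjacent to the face $R$. All of its tails then point away from any compact subset of $X_R$. We do not treat Archimedean fields, the spaces $G/U_P$ of \cite{BK18}, or the $L$-monoids studied in \cite{HY}.

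\section{Preliminaries}

Let $q$ be the order of the residue field of $F$. We use bold letters for varieties over $F$ and ordinary letters for their $F$-points. A prime denotes the derived group of an algebraic group, so that $M'=[\mathbf M,\mathbf M](F)$. Parabolic subgroups are defined over $F$ unless we say otherwise.

Fix a Levi subgroup $M$, and let $\PM$ be the set of parabolic subgroups with Levi factor $M$. For a parabolic subgroup $R\supset M$, write $R=L_RU_R$ with $M\subset L_R$, and put $\mathbf G_R=\mathbf L_R'$ and $\mathbf X_R=\mathbf G/\mathbf R'$. The group $\mathbf G_R$ is simply connected, so $H^1(F,\mathbf R')$ is trivial by the theorem of Kneser and Bruhat--Tits \cite{BT}. Thus $X_R=G/R'$, and $T=M/M'$ is the group of $F$-points of a torus. For $P\in\PM$, the group $T$ acts freely on the right of $X_P$ with quotient $G/P$. We write $\delta_P$ for the modulus character of $P$.

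Fix a minimal Levi subgroup $M_0\subset M$ with relative Weyl group $W$. Tensoring the groups of $F$-rational characters of $L_R$, $M$ and $M_0$ with $\R$ gives spaces $\fa_R\subset\fa\subset\fa_0$. Choose a $W$-invariant inner product on $\fa_0$. Define $H:T\to\fa$, and the real part $\re\chi\in\fa$ of a character $\chi:T\to\C^\times$, by
\[
|\lambda(t)|=q^{-(\lambda,H(t))},\qquad |\chi(t)|=q^{-(\re\chi,H(t))},
\]
where $\lambda$ runs over the $F$-rational characters of $M$. The map $H$ is proper and its image is a lattice. The set $\widehat T$ of characters of $T$ is a disjoint union of complex tori.

Let $\Sigma(P)\subset\fa$ be the set of indivisible roots of the split center of $M$ in $U_P$, and let $\Sigma=\Sigma(P)\sqcup-\Sigma(P)$. The hyperplanes $\alpha^\perp$ divide $\fa$ into chambers, which are indexed by $\PM$. Their faces are indexed by the parabolic subgroups $R\supset M$. We call $P$ and $Q$ \emph{adjacent} if $\Sigma(P)\setminus\Sigma(Q)$ has one element. Any $P,Q\in\PM$ are joined by a minimal gallery of adjacent parabolic subgroups, which crosses each separating hyperplane once. If $P,Q\subset R$, then so is every member of this gallery.

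For $Q\in\PM$ and $R\supset M$, put $Q_R=(Q\cap L_R)U_R$. This is Tits's projection of the chamber $Q$ to the face $R$. It belongs to $\PM$ and is contained in $R$. By its definition,
\begin{gather}
\text{every root in }\Sigma(Q_R)\setminus\Sigma(Q)\text{ occurs in }U_R,\label{eq:proj1}\\
\Sigma(Q_R)\setminus\Sigma(Q_1)\subset\Sigma(Q)\quad\text{for all }Q_1\in\PM\text{ with }Q_1\subset R.\label{eq:proj2}
\end{gather}

For $\alpha\in\Sigma$, let $U_\alpha$ be the unipotent group attached to the positive multiples of $\alpha$. Let $G_\alpha$ be the derived group of the Levi subgroup generated by $M$ and $U_{\pm\alpha}$, and put $T_\alpha=(M\cap G_\alpha)/M'\subset T$. Then $H(T_\alpha)$ is a lattice in $\R\alpha$. Choose $t_\alpha\in T_\alpha$ so that $H(t_\alpha)$ generates this lattice and is a positive multiple of $\alpha$, with $t_{-\alpha}=t_\alpha^{-1}$. The function $z=\chi(t_\alpha)$ identifies each component of $\widehat T_\alpha$ with $\C^\times$. For $\chi\in\widehat T$ we have $|\chi(t_\alpha)|<1$ if and only if $(\re\chi,\alpha)>0$.

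Finally, fix a special maximal compact subgroup $K$ with $G=KP$ for all $P\in\PM$. Define $h_P:X_P\to\fa$ by $h_P(kP'\cdot t)=H(t)$ for $k\in K$ and $t\in T$. This map is proper and locally constant. If $P\subset R$ and $\mu\in\fa_R$, then the function $(\mu,h_P(\cdot))$ is pulled back from a locally constant function on $X_R$.

\section{The affine closure of $X_P$}

In this section, we collect the geometric facts that we will use. They go back to \cite{VP}, and we include the proofs since $G$ need not be split. Put $\overline{\mathbf X}_R=\operatorname{Spec}F[\mathbf G]^{\mathbf R'}$. For $P\subset R$, the projection $\mathbf X_P\to\mathbf X_R$ extends to a map $\pi_R:\overline{\mathbf X}_P\to\overline{\mathbf X}_R$. The fiber of $\mathbf X_P\to\mathbf X_R$ over the base point is $\mathbf Y_P=\mathbf G_R/(\mathbf P\cap\mathbf G_R)'$. Let $C_P\subset\fa$ be the closed convex cone spanned by $\Sigma(P)$.

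\begin{lemma}\label{lem:geom}
Let $R_1,\dots,R_r$ be the maximal proper parabolic subgroups containing $P$.
\begin{enumerate}
\item The natural map $\oX_P\to X_G\times\prod_i\oX_{R_i}$ is a closed embedding.
\item The space $X_P$ is open in $\oX_P$. Each $\pi_R$ has a canonical section, and these sections give a decomposition $\oX_P=\bigsqcup_{R\supset P}X_R$ in which $X_G$ is closed.
\item A set $Z\subset X_P$ is bounded if and only if $h_P(Z)\subset B+C_P$ for some bounded set $B\subset\fa$.
\item The open subvariety $\mathbf V_R=\pi_R^{-1}(\mathbf X_R)$ of $\overline{\mathbf X}_P$ is $\mathbf G\times^{\mathbf R'}\overline{\mathbf Y}_P$. The stratum $X_R$ meets the fiber $\oY_P$ in its unique $\mathbf G_R$-fixed point, which we call the vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a separable closure of $F$, the coordinate ring of $\overline{\mathbf X}_P$ is $\bigoplus_\lambda E_\lambda$. Here $\lambda$ runs over the dominant characters of $\mathbf P$, and $E_\lambda$ is the space of regular functions with $f(gp)=\lambda(p)f(g)$. We have $E_\lambda E_\mu=E_{\lambda+\mu}$ by \cite{RR}. Since $\mathbf G'$ is simply connected, each $\lambda$ is the sum of a character of $\mathbf G$ and dominant characters of the $\mathbf R_i$. This proves (1).

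Suppose that $\lambda$ is ample on $\mathbf G/\mathbf P$ and $f\in E_\lambda$. The locus $f\neq0$ in $\mathbf X_P$ is affine, so it equals the same locus in $\overline{\mathbf X}_P$. Hence $\mathbf X_P$ is the open subset on which no $E_\lambda$ vanishes identically. The dominant characters of $\mathbf R$ form a face of the monoid of all $\lambda$. Projection onto the corresponding summands is therefore a ring homomorphism, and it defines the section of $\pi_R$.

For a point $x$ of $\overline{\mathbf X}_P$, consider the set of $\lambda$ for which $E_\lambda$ does not vanish at $x$. Since $E_\lambda E_\mu=E_{\lambda+\mu}$, this set is a face. It thus corresponds to a parabolic subgroup $\mathbf R\supset\mathbf P$ over the separable closure, and $x\in\mathbf X_R$. If $x$ is an $F$-point, then the face is Galois-stable and $\mathbf R$ is defined over $F$. This proves (2).

A set $Z$ is bounded if and only if every function in every $E_\lambda$ is bounded on it. The largest absolute value at $x\in X_P$ of the members of a basis of $E_\lambda$ is comparable, uniformly in $x$, to $q^{-(\bar\lambda,h_P(x))}$. Here $\bar\lambda\in\fa$ is the Galois average of $\lambda$. These averages span the closed chamber of $P$, whose dual cone is $C_P$. This proves (3).

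Localizing at the functions $f$ above, taken for $\mathbf R$, shows that $\mathbf V_R$ is the relative spectrum over $\mathbf X_R$ of the direct image of $\mathcal O_{\mathbf X_P}$. Since $\mathbf X_P=\mathbf G\times^{\mathbf R'}\mathbf Y_P$, flat base change along $\mathbf G\to\mathbf X_R$ gives the first claim of (4). The section of $\pi_R$ is equivariant, so it meets $\oY_P$ in a fixed point. By (2), applied to $G_R$, there is only one.
\end{proof}

Every compact open set $\Omega\subset X_R$ admits a continuous section $s:\Omega\to G$. By Lemma \ref{lem:geom}(4), the map $(\omega,y)\mapsto s(\omega)y$ is a homeomorphism
\begin{equation}\label{eq:chart}
\Omega\times\oY_P\xrightarrow{\ \sim\ }\pi_R^{-1}(\Omega).
\end{equation}
The tensor product in Theorem \ref{thm:germs} refers to such a chart.

\section{Fourier transforms and the Schwartz space}\label{sec:fourier}

In this section, we define the operators $\Fo_{Q|P}$ and prove two facts about them. The first locates their poles, and the second says that they act along the fibers of the maps $\pi_R$.

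\subsection{Background and setup}

Fix Haar measures on $G$, $M'$ and the groups $U_\alpha$. We use the product measures on $U_P$ and $U_Q\cap U_{P^-}$, and the quotient measure on $X_P$. The group $T$ acts unitarily on $L^2(X_P)$ by
\[
(t\cdot f)(x)=\delta_P(t)^{-1/2}f(xt^{-1}),
\]
so that $\supp(t\cdot f)=(\supp f)\,t$. Let $I_P(\chi)$ be the normalized induction of $\chi$, realized on smooth functions with $\phi(gmu)=\delta_P^{-1/2}\chi^{-1}(m)\phi(g)$. The Mellin transform
\[
f_\chi(x)=\int_Tf(xt)\,\delta_P^{1/2}(t)\chi(t)\,dt
\]
identifies the $(T,\chi)$-coinvariants of $\Cc(X_P)$ with $I_P(\chi)$, and $(t\cdot f)_\chi=\chi(t)f_\chi$.

Let $\Gamma\subset G$ be a compact open subgroup. The set $\Gamma\backslash X_P$ is a finite union of $T$-orbits with compact open stabilizers. Choose an open subgroup $T_\Gamma$ contained in all of these stabilizers, for all $P\in\PM$, and put
\[
\A=\C[T/T_\Gamma],\qquad\Lambda_P=\Cc(X_P)^\Gamma.
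\]
Then $\A$ is the ring of regular functions on a finite union of components of $\widehat T$, and $\Lambda_P$ is a finitely generated projective $\A$-module. The Mellin transform identifies $\Lambda_P$ with the regular sections of $I_P(\chi)^\Gamma$. It identifies $L^2(X_P)^\Gamma$ with the square-integrable sections over the unitary characters. Elements of $L^2(X_P)^\Gamma$ are locally constant functions, since $\Gamma$-orbits are open.

We recall from \cite[\S\S IV.1, IV.3]{Wa} the standard intertwining operators
\[
(J_{Q|P}(\chi)\phi)(g)=\int_{U_Q\cap U_{P^-}}\phi(gu)\,du.
\]
The integral converges absolutely if $(\re\chi,\alpha)$ is large for all $\alpha\in\Sigma(P)\setminus\Sigma(Q)$, and it continues to a rational function of $\chi$. These operators are multiplicative along minimal galleries. For unitary $\chi$, the adjoint of $J_{Q|P}(\chi)$ is $J_{P|Q}(\chi)$.

Suppose that $\Sigma(P)\setminus\Sigma(Q)=\{\alpha\}$, and let $J^\alpha$ be the corresponding operator for $G_\alpha$. Put $\phi_g(y)=\phi(gy)$ for $y\in G_\alpha$. Then
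\begin{equation}\label{eq:rankone}
(J_{Q|P}(\chi)\phi)(g)=\bigl(J^\alpha(\chi|_{T_\alpha})\phi_g\bigr)(1).
\end{equation}
A $\Gamma$-fixed vector is determined by its values at finitely many $g$. So a function on $\widehat T_\alpha$ which clears the poles of $J^\alpha$ also clears those of $J_{Q|P}$ on $\Gamma$-fixed vectors. Moreover,
\[
J_{P|Q}(\chi)J_{Q|P}(\chi)=j_\alpha(\chi)
\]
is a scalar. The function $j_\alpha=j_{-\alpha}$ is rational on $\widehat T_\alpha$ and is not identically zero on any component. It is nonnegative on unitary characters.

\subsection{The space $\Sch(G,M)$}

\begin{defn}\label{def:norm}
A \emph{normalization} is a family of rational functions $c_\alpha$ on $\widehat T_\alpha$, for $\alpha\in\Sigma$, such that:
\begin{enumerate}
\item[(N1)] $c_\alpha c_{-\alpha}j_\alpha=1$, and $|c_\alpha|^2j_\alpha=1$ on unitary characters;
\item[(N2)] $c_\alpha$ has no zero or pole at which $|\chi(t_\alpha)|>1$.
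\end{enumerate}
Given a normalization, we put
\[
\Fo_{Q|P}(\chi)=\prod_{\alpha\in\Sigma(P)\setminus\Sigma(Q)}c_\alpha(\chi)\cdot J_{Q|P}(\chi).
\]
\end{defn}

For adjacent $P$ and $Q$, condition (N1) says that $\Fo_{Q|P}(\chi)$ has inverse $\Fo_{P|Q}(\chi)$ and is unitary for generic unitary $\chi$. Multiplicativity along minimal galleries then gives $\Fo_{P_3|P_2}\Fo_{P_2|P_1}=\Fo_{P_3|P_1}$ for all triples. We obtain unitary $G\times T$-equivariant operators $\Fo_{Q|P}:L^2(X_P)\to L^2(X_Q)$.

Following \cite{BK02}, we use these operators to identify all the spaces $L^2(X_P)$ with a single space $L^2(G,M)$. Inside it we put
\[
\Sch_R=\sum_{Q\in\PM,\ Q\subset R}\Cc(X_Q),\qquad\Sch(G,M)=\Sch_G.
\]
The space $\Sch(X_P)$ is $\Sch(G,M)$, viewed as a space of functions on $X_P$. Since taking $\Gamma$-invariants is exact, $\Sch_R^\Gamma=\sum_{Q\subset R}\Lambda_Q$.

The existence part of the next lemma is the factorization argument used by Langlands to normalize intertwining operators; see \cite[\S4]{Ar}.

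\begin{lemma}\label{lem:norm}
Normalizations exist, and $\Sch(X_P)$ does not depend on the choice of one.
\end{lemma}

\begin{proof}
Choose one root $\alpha$ from each pair $\pm\alpha$, and work on one component of $\widehat T_\alpha$ with coordinate $z$. Since $1/j_\alpha$ is nonnegative on the unit circle, its divisor on $\C^\times$ is invariant under $z\mapsto1/\bar z$ and has even multiplicities on the circle. Let $c$ be a rational function whose divisor is the part inside the circle plus half of the part on it. Then $c(z)\overline{c(1/\bar z)}j_\alpha(z)$ is a monomial which is nonnegative on the circle, hence a positive constant. Rescale $c$ to make this constant $1$, and take $c_\alpha(z)=c(z)$ and $c_{-\alpha}(z)=\overline{c(1/\bar z)}$.

The ratio of two choices of $c_\alpha$ has absolute value $1$ on the circle, and has no zeros or poles with $|z|>1$. By reflection it has none on $\C^\times$. It therefore acts on each $\Lambda_P$ through a unit of $\A$, and so $\Fo_{P|Q}\Lambda_Q$ is the same for both choices.
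\end{proof}

Now suppose that $G$ is split. Take a principal $\mathfrak{sl}_2$-triple $(e,h,f)$ in the dual Lie algebra of $M$, and let $\mathfrak u_\alpha^\vee$ be the subalgebra dual to $U_\alpha$. Choose a basis of $(\mathfrak u_\alpha^\vee)^e$ consisting of eigenvectors for $Z(M^\vee)$ and $h$, with eigenvalues $\lambda_i$ and $2s_i$. Then $s_i\ge0$, and each $\lambda_i$ is a cocharacter of $T_\alpha$ in the direction of $\alpha$.

For a nontrivial additive character $\psi$ of $F$, the operators of \cite[\S1.5]{BK02} are obtained by convolving the unnormalized operators with the distributions $(\lambda_i)_!(\psi(x)|x|^{s_i}dx)$. On Mellin transforms they have the form given in Definition \ref{def:norm} (cf.\ \cite{GHL}), with $c_\alpha$ a positive constant times
\[
\prod_i\gamma(-s_i,\chi\circ\lambda_i,\psi)
=\prod_i\varepsilon(-s_i,\chi\circ\lambda_i,\psi)\,
\frac{L(1+s_i,\chi^{-1}\circ\lambda_i)}{L(-s_i,\chi\circ\lambda_i)}.
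\]
Condition (N1) is the unitarity and composition law of \cite[Theorem 1.4]{BK02}. The $i$th factor has zeros and poles only where $\chi\circ\lambda_i$ is $|\cdot|^{s_i}$ or $|\cdot|^{1+s_i}$, which gives (N2). Thus $\Sch(G,M)$ is the space of Braverman and Kazhdan. Changing $\psi$ in any factor multiplies it by a unit, so conventions on $\psi$ do not affect this space.

\subsection{Example in Type $\mathbf A$}\label{sec:exampleA}

Let $G=SL_n(F)$, and let $P$ be the stabilizer of a line. Then $X_P=F^n\setminus\{0\}$, $T=F^\times$ and $\delta_P=|\cdot|^n$. The operator $\Fo_{P^-|P}$ is the usual Fourier transform, and $c_\alpha(\chi)=\gamma(-\tfrac{n-2}{2},\chi,\psi)$. We have $\Sch(X_P)=\Cc(F^n)$. If $t_\alpha$ is a uniformizer, then
\[
(1-q^{-n/2}t_\alpha)\,\Sch(X_P)\subset\Cc(X_P).
\]
So a Schwartz function is a geometric series of translates of a test function, whose supports move toward the origin. We next prove this in general.

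\subsection{Poles of the Fourier transforms}

\begin{proposition}\label{prop:poles}
For each $\Gamma$ there are polynomials $p_\beta\in\C[z]$, for $\beta\in\Sigma$, with no zeros in the closed unit disc, such that for all $P,Q\in\PM$,
\[
\prod_{\beta\in\Sigma(Q)\setminus\Sigma(P)}p_\beta(t_\beta)\cdot\Lambda_P\subset\Lambda_Q.
\]
\end{proposition}

We will deduce this from the following lemma. Its proof uses Rallis's observation on the open cell (see \cite[\S4]{Sh}) and a comparison of exponents which mirrors the one in the Langlands classification.

\begin{lemma}\label{lem:holo}
Suppose that $G$ is semisimple and $\Sigma(P)=\{\alpha\}$. Then $J_{P^-|P}$ is regular at every $\chi_0$ with $(\re\chi_0,\alpha)<0$.
\end{lemma}

\begin{proof}
Here $\widehat T$ has dimension one, and $\nu=\re\chi_0$ equals $-s\alpha$ for some $s>0$. Suppose that there is a pole at $\chi_0$. The leading Laurent coefficient is then a nonzero $G$-map $A:I_P(\chi_0)\to I_{P^-}(\chi_0)$. By Frobenius reciprocity, $\phi\mapsto(A\phi)(1)$ induces a nonzero $M$-map
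\[
\ell:r_{P^-}I_P(\chi_0)\to\chi_0,
\]
where $r_{P^-}$ is the normalized Jacquet functor.

Let $\phi$ be supported in the open cell $P^-P$, and extend it to a family $\phi_\chi$ with constant restriction to $K$. The integral defining $(J_{P^-|P}(\chi)\phi_\chi)(1)$ runs over a compact set independent of $\chi$. It is therefore regular in $\chi$, and $\ell(\phi)=0$.

Thus $\chi_0$ is a subquotient of one of the terms in the geometric lemma \cite[\S2.12]{BZ77} attached to the other cells. Such a term is given by an element $w\in W$ outside the Weyl group $W_M$ of $M$. It is normalized parabolic induction to $M$ of the $w$-translate of the character
\[
r_{M\cap w^{-1}P^-w}(\chi_0)=\chi_0\,\delta_{M\cap w^{-1}P^-w}^{-1/2}.
\]
The real part of this character is $\nu-\rho_w\in\fa_0$. Here $\rho_w$ is half the sum, with multiplicities, of the relative roots $\gamma$ of $M$ with $(w\gamma,\alpha)<0$. In particular $(w\rho_w,\alpha)\le0$.

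The split center of $M$ acts on this term by a character whose real part is the projection of $w(\nu-\rho_w)$ to $\fa$. The stabilizer of $\alpha$ in $W$ is $W_M$, so $w\alpha\neq\alpha$. Hence
\[
(w(\nu-\rho_w),\alpha)\ \ge\ -s(w\alpha,\alpha)\ >\ -s(\alpha,\alpha)=(\nu,\alpha).
\]
So $\chi_0$ cannot be a subquotient of this term, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poles}]
First suppose that $\Sigma(Q)\setminus\Sigma(P)=\{\beta\}$, and put $\alpha=-\beta$. By Lemma \ref{lem:holo} for $G_\alpha$ and by (N2), the operator $c_\alpha J^\alpha$ is regular where $|\chi(t_\alpha)|>1$. On the circle $|\chi(t_\alpha)|=1$ it is generically unitary. A rational function of one variable which is bounded on the circle has no pole there. So all poles of $c_\alpha J^\alpha$ satisfy $|\chi(t_\beta)|>1$.

Only finitely many components of $\widehat T_\alpha$ contribute to $\Gamma$-fixed vectors. Let $p_\beta$ vanish to high order at the values of $\chi(t_\beta)$ at the poles on these components, and nowhere else. By \eqref{eq:rankone}, $p_\beta(\chi(t_\beta))\Fo_{Q|P}(\chi)$ is regular on $\Gamma$-fixed vectors. This says that $p_\beta(t_\beta)\Lambda_P\subset\Lambda_Q$. We may choose one $p_\beta$ for all adjacent pairs with this root $\beta$. The general case follows by composing along a minimal gallery.
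\end{proof}

The Taylor coefficients of $1/p_\beta$ are absolutely summable, and $t_\beta$ acts unitarily. This gives the following consequence.

\begin{corollary}\label{cor:series}
Let $f\in\Cc(X_P)$ and $\Sigma(Q)\setminus\Sigma(P)=\{\beta_1,\dots,\beta_d\}$. There are $f_1\in\Cc(X_Q)$ and absolutely summable scalars $b_n$ such that, in $L^2(G,M)$,
\[
f=\sum_{n\in\mathbb Z_{\ge0}^d}b_n\,t_{\beta_1}^{n_1}\cdots t_{\beta_d}^{n_d}\cdot f_1.
\]
\end{corollary}

\subsection{Fourier transforms along fibers}

Fix $R\supset M$. The map $Q\mapsto Q\cap G_R$ is a bijection from $\{Q\in\PM:Q\subset R\}$ onto the set of parabolic subgroups of $G_R$ with Levi factor $M\cap G_R$. For a root $\alpha$ in $L_R$, the groups $G_\alpha$, $T_\alpha$ and $U_\alpha$ are the same for $G$ and for $G_R$. Our normalization therefore restricts to one for $G_R$, which defines operators $\Fo^R_{Q|P}:L^2(Y_P)\to L^2(Y_Q)$.

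\begin{lemma}\label{lem:fibers}
Let $P,Q\in\PM$ be contained in $R$. In a chart \eqref{eq:chart}, we have
\[
\Fo_{Q|P}(\varphi\otimes f)=\varphi\otimes\Fo^R_{Q|P}f
\qquad(\varphi\in C^\infty(\Omega),\ f\in L^2(Y_P)).
\]
In particular, $\Fo_{Q|P}$ commutes with multiplication by functions pulled back from $\Cc(X_R)$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma(P)\setminus\Sigma(Q)=\{\alpha\}$ and, by continuity, that $f\in\Cc(Y_P)$. For a test function $u$ on $X_P$ or $Y_P$, put
\[
(\Rad u)(g)=\int_{U_{-\alpha}}u(gn)\,dn.
\]
When $(\re\chi,\alpha)$ is large, Fubini's theorem gives $(\Rad u)_\chi=J_{Q|P}(\chi)u_\chi$, with absolutely convergent integrals.

Let $T^0$ be a compact open subgroup of $T_\alpha$ fixing $f$. Choose a non-zero-divisor $a\in\C[T_\alpha/T^0]$ such that $b=ac_\alpha$ and $bJ^\alpha$ are regular on the corresponding components of $\widehat T_\alpha$. Comparing Mellin transforms, we get
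\[
a\cdot\Fo_{Q|P}(\varphi\otimes f)=b\cdot\Rad(\varphi\otimes f),\qquad
a\cdot\Fo^R_{Q|P}f=b\cdot\Rad f.
\]
The group $U_{-\alpha}$ lies in $G_R$, the group $T_\alpha$ is represented in $G_R$, and $\delta_Q=\delta_{Q\cap G_R}$ on $T_\alpha$. So $\Rad$, $a$ and $b$ act only on the second factor of $\Omega\times Y_Q$. It follows that $a$ kills
\[
\Fo_{Q|P}(\varphi\otimes f)-\varphi\otimes\Fo^R_{Q|P}f.
\]
The zeros of $a$ have measure zero among the unitary characters trivial on $T^0$. Hence $a$ is injective on $L^2(X_Q)^{T^0}$, and this difference vanishes.

The last statement follows because the functions $\varphi\otimes f$, for varying $\Omega$, span a dense subspace of $L^2(X_P)$.
\end{proof}

Thus $\Cc(X_R)$ acts on $L^2(G,M)$ by bounded operators. This action is pointwise multiplication on $X_Q$ for \emph{every} $Q\in\PM$ contained in $R$.

\section{The Schwartz sheaf}

In this section, we prove Theorems \ref{thm:local} and \ref{thm:germs}. Both follow from a description of how $\Cc(X_R)$ acts on the summands of $\Sch(G,M)$.

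\subsection{Truncation along a face}

\begin{proposition}\label{prop:trunc}
Let $R\supset M$ be a parabolic subgroup, and let $\varphi\in\Cc(X_R)$. For every $Q\in\PM$, whether or not it is contained in $R$, we have
\[
\varphi\cdot\Cc(X_Q)\subset\Cc(X_{Q_R}).
\]
In particular, $\varphi\cdot\Sch(G,M)\subset\Sch_R$.
\end{proposition}

\begin{proof}
Let $f\in\Cc(X_Q)$. By Corollary \ref{cor:series} and \eqref{eq:proj1},
\[
f=\sum_nb_n\,t_{\beta_1}^{n_1}\cdots t_{\beta_d}^{n_d}\cdot f_1,
\]
where $f_1\in\Cc(X_{Q_R})$ and every $\beta_i$ occurs in $U_R$. Since $Q_R\subset R$, we may compute the action of $\varphi$ on $X_{Q_R}$, and we may do so term by term.

Choose $\mu\in\fa_R$ in the face of $R$, so that $(\mu,H(t_{\beta_i}))>0$ for all $i$. The function $(\mu,h_{Q_R}(\cdot))$ comes from $X_R$, so it is bounded above on the preimage of $\supp\varphi$. On the support of the $n$th term it is at least
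\[
\min_{x\in\supp f_1}(\mu,h_{Q_R}(x))+\sum_in_i\,(\mu,H(t_{\beta_i})).
\]
Hence $\varphi$ kills all but finitely many terms. It sends each of the remaining terms into $\Cc(X_{Q_R})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

By Corollary \ref{cor:series}, an element of $\Cc(X_Q)$, viewed as a function on $X_P$, is a series of translates of some $f_1\in\Cc(X_P)$. The translations are by products of elements $t_\beta$ with $\beta\in\Sigma(P)$. So $h_P$ maps its support into $h_P(\supp f_1)+C_P$. By Lemma \ref{lem:geom}(3), every Schwartz function has bounded support.

Now let $f\in\Sch(X_P)$, and let $\varphi$ be locally constant on $\oX_P$. We use the closed embedding of Lemma \ref{lem:geom}(1). On the compact closure of $\supp f$, the function $\varphi$ agrees with a finite sum of products of functions pulled back from $\Cc(X_G)$ and from the spaces $\Cc(\oX_{R_i})$. It is enough to show that multiplication by each such factor preserves $\Sch(X_P)$. For $\Cc(X_G)$, this is Proposition \ref{prop:trunc} with $R=G$.

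It remains to treat $\varphi\in\Cc(\oX_R)$, where $R\supset P$ is a maximal proper parabolic subgroup. Lemma \ref{lem:geom}(2), applied to $R$, gives $\oX_R=X_R\sqcup X_G$. Let $\varphi_0\in\Cc(X_G)$ be the restriction of $\varphi$ to the closed stratum. Let $Z\subset\oX_R$ be a compact open set containing $\pi_R(\supp f)$, and put
\[
\varphi_1=\mathbf 1_Z\cdot(\varphi-\varphi_0\circ\pi_G).
\]
This function is locally constant, is compactly supported, and vanishes on $X_G$. So $\varphi_1\in\Cc(X_R)$. We have $\varphi f=\varphi_0f+\varphi_1f$, and both terms lie in $\Sch(X_P)$ by Proposition \ref{prop:trunc}.

Finally, for an open set $V\subset\oX_P$, let $\underline{\Sch}(V)$ consist of the functions $f$ on $V\cap X_P$ such that $\varphi f$, extended by zero, lies in $\Sch(X_P)$ for all $\varphi\in\Cc(V)$. Locally constant partitions of unity show that this is a sheaf. By the two statements just proved, its compactly supported sections are the elements of $\Sch(X_P)$. Its sections over an open subset of $X_P$ are all the locally constant functions, since $\Cc(X_P)\subset\Sch(X_P)$.\qed

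\subsection{Proof of Theorem \ref{thm:germs}}

Suppose that the support of $f\in\Sch(X_P)$ has compact closure in $V_R$. Then $f=\mathbf 1_\Omega f$ for some compact open $\Omega\subset X_R$, so $f\in\Sch_R$ by Proposition \ref{prop:trunc}.

Conversely, each element of $\Cc(X_Q)$ with $Q\subset R$ is fixed by some $\mathbf 1_\Omega$. By Lemma \ref{lem:fibers} it is supported over $\Omega$ as a function on $X_P$ as well. Its support is bounded and $\pi_R^{-1}(\Omega)$ is closed in $\oX_P$, so its support has compact closure in $V_R$.

The Schwartz functions supported over $\Omega$ therefore form the space $\mathbf 1_\Omega\Sch_R$. By Lemma \ref{lem:fibers}, this space is
\[
\sum_{Q\subset R}\Fo_{P|Q}\bigl(C^\infty(\Omega)\otimes\Cc(Y_Q)\bigr)
=C^\infty(\Omega)\otimes\sum_{Q\subset R}\Fo^R_{P|Q}\Cc(Y_Q)
=C^\infty(\Omega)\otimes\Sch(Y_P).
\]
The statement about stalks now follows from Lemma \ref{lem:geom}(4).\qed

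\begin{example}
Let $G=SL_n(F)$ with $n\ge3$, and let $P$ be the stabilizer of a line and a hyperplane containing it. Then $\oX_P$ is the quadric cone of pairs $(v,v^*)$ with $\langle v,v^*\rangle=0$, and $X_P$ is the locus where both vectors are nonzero. There are six chambers. Along each of the two intermediate strata we have $G_R=SL_{n-1}(F)$ and $\oY_P=F^{n-1}$. By Theorem \ref{thm:germs} and Section \ref{sec:exampleA}, the restriction of $\underline{\Sch}$ to the complement of the origin is the sheaf of locally constant functions.
\end{example}

\section{The Schwartz space as a $T$-module}

In this section, we prove Theorems \ref{thm:proj} and \ref{thm:support}. We say that $Q\in\PM$ is \emph{dominant for} $\chi$ if $(\re\chi,\beta)\ge0$ for all $\beta\in\Sigma(Q)$. Every $\chi$ admits such a $Q$. We then have $|\chi(t_\beta)|\le1$, and hence
\begin{equation}\label{eq:nonzero}
p_\beta(\chi(t_\beta))\neq0\qquad\text{for all }\beta\in\Sigma(Q).
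\end{equation}

\subsection{Localization at a character}

Theorem \ref{thm:proj} is the case $R=G$ of the following result.

\begin{proposition}\label{prop:localize}
For every parabolic subgroup $R\supset M$, the smooth $T$-module $\Sch_R$ is projective. If $Q$ is dominant for $\chi$, then the inclusion $\Cc(X_{Q_R})\subset\Sch_R$ identifies the $(T,\chi)$-coinvariants of $\Sch_R$ with $I_{Q_R}(\chi)$.
\end{proposition}

\begin{proof}
Fix $\Gamma$, let $\chi$ be a point of $\operatorname{Spec}\A$, and let $Q$ be dominant for $\chi$. Let $Q_1\in\PM$ be contained in $R$. By Proposition \ref{prop:poles}, \eqref{eq:proj2} and \eqref{eq:nonzero}, some element of $\A$ which does not vanish at $\chi$ maps $\Lambda_{Q_1}$ into $\Lambda_{Q_R}$. So the inclusion $\Lambda_{Q_R}\subset\Sch_R^\Gamma$ becomes an equality after localizing at $\chi$. Taking fibers at $\chi$ and shrinking $\Gamma$ gives the second claim.

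It also follows that the finitely generated $\A$-module $\Sch_R^\Gamma$ is locally projective, hence projective. Since $T_\Gamma$ is compact, it is projective as a smooth $T$-module. The space $\Sch_R$ is the direct sum of its $K$-isotypic components, and each of these is a direct summand of some $\Sch_R^\Gamma$. This gives the first claim.
\end{proof}

Theorem \ref{thm:germs} reduces the study of all stalks of $\underline{\Sch}$ to that of the stalk at a vertex. We can now compute the coinvariants of the latter.

\begin{corollary}
Suppose that $G$ is semisimple, and let $R_1,\dots,R_r$ be the maximal proper parabolic subgroups containing $P$. The stalk of $\underline{\Sch}$ at the vertex of $\oX_P$ is $\Sch(G,M)/\sum_i\Sch_{R_i}$. If $Q$ is dominant for $\chi$, then the space of $(T,\chi)$-coinvariants of this stalk is
\[
I_Q(\chi)\Big/\sum_i\Fo_{Q|Q_{R_i}}(\chi)\,I_{Q_{R_i}}(\chi).
\]
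\end{corollary}

\begin{proof}
By Lemma \ref{lem:geom}, the open sets $V_{R_i}$ cover the complement of the vertex. By Theorems \ref{thm:local} and \ref{thm:germs} and a partition of unity, the Schwartz functions which vanish near the vertex form the space $\sum_i\Sch_{R_i}$. The operators in the formula are regular at $\chi$ by Proposition \ref{prop:poles} and \eqref{eq:nonzero}. The formula follows from Proposition \ref{prop:localize}, since taking coinvariants is right exact.
\end{proof}

\subsection{Proof of Theorem \ref{thm:support}}

The conditions are necessary by Theorem \ref{thm:local}, applied to $P$ and to $P^-$. For the converse, let $f\in L^2(G,M)^\Gamma$ have bounded support on both $X_P$ and $X_{P^-}$.

Let $g\in\Lambda_P\cap\Lambda_{P^-}$, and consider the function $t\mapsto\langle f,t\cdot g\rangle$ on $T/T_\Gamma$. Computing it on $X_P$ and using Lemma \ref{lem:geom}(3), we see that it vanishes unless $H(t)\in B+C_P$, for some bounded set $B$. Computing it on $X_{P^-}$, we see that it vanishes unless $H(t)\in B-C_P$, after enlarging $B$. The closed cone $C_P$ contains no line, so the intersection of these two sets is bounded. This function therefore has finite support.

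Now let $\chi$ be a point of $\operatorname{Spec}\A$, and let $Q$ be dominant for $\chi$. Put
\[
p=\prod_{\beta\in-\Sigma(Q)}p_\beta(t_\beta),\qquad
p^*=\prod_{\beta\in-\Sigma(Q)}\overline{p}_\beta(t_\beta^{-1}),
\]
where $\overline p_\beta$ is obtained from $p_\beta$ by conjugating its coefficients. Then $p^*$ is the adjoint of $p$. Proposition \ref{prop:poles} gives $p\Lambda_Q\subset\Lambda_P\cap\Lambda_{P^-}$. So for every $g\in\Lambda_Q$, the function
\[
t\mapsto\langle p^*f,t\cdot g\rangle=\langle f,t\cdot pg\rangle
\]
has finite support. Take for $g$ the characteristic functions of finitely many $\Gamma$-orbits whose $T$-translates cover $X_Q$. We find that $p^*f$ is supported on finitely many $\Gamma$-orbits in $X_Q$, and so $p^*f\in\Lambda_Q$.

For $\beta\in-\Sigma(Q)$ we have $|\chi(t_\beta^{-1})|\le1$, and $\overline p_\beta$ has no zeros in the closed unit disc. Hence $p^*$ does not vanish at $\chi$. We have shown that the ideal
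\[
\{a\in\A:a\cdot f\in\Sch(G,M)\}
\]
is contained in no maximal ideal of $\A$. It therefore contains $1$, and $f\in\Sch(G,M)$.\qed

\begin{corollary}
The space $\Sch(G,M)$ is the only space of $G$-smooth vectors in $L^2(G,M)$ which contains every $\Cc(X_Q)$ and whose elements have bounded support on every $X_Q$.
\end{corollary}

\begin{proof}
It has these properties by Theorem \ref{thm:local}. Any such space contains $\Sch(G,M)$ by definition, and is contained in it by Theorem \ref{thm:support}.
\end{proof}

\end{document}
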